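\documentclass{siamltex}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}
\def\eq#1{(\ref{#1})}
\def\eps{\varepsilon}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\om{\omega}
\def\pa{\partial}
\def\bc{\bar c}
\def\la{\langle}
\def\ra{\rangle}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\pf#1{\medskip{\it Proof of #1}.\quad}
\def\done{$\square$\bigskip}

\begin{document}

\title{Almost global existence and shock formation for periodic sound
waves in a gas with varying entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the lifespan of small, smooth, spatially periodic solutions
of the inhomogeneous nonlinear wave equation, and in particular of the
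one-dimensional compressible Euler equations. At constant entropy, a
wave of amplitude $\eps$ breaks after a time of order $1/\eps$. We
prove that, for almost every analytic entropy profile, all smooth
perturbations of the stationary state are free of shocks for longer
than any power of $1/\eps$. We also prove that this cannot be improved
to global existence: every stationary state of a polytropic gas is a
$C^\infty$ limit of data whose gradients blow up in finite time.
\end{abstract}

\section{Introduction}

This paper concerns the periodic initial value problem for the
inhomogeneous nonlinear wave equation, written as the system
\beq\label{sys}
  v_t-u_x=0,\qquad u_t+p(v,x)_x=0,\qquad x\in\T=\mathbb R/2\pi\Z ,
\eeq
where $p$ is smooth for $v>0$, and $p_v<0$. The wavespeeds are
$\pm c$, with $c=\sqrt{-p_v}$. The main example is smooth gas flow in
a Lagrangian frame. There the entropy $S=S(x)$ does not depend on
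time, and for a polytropic gas, in suitable units,
\beq\label{poly}
  p=e^{S(x)}\,v^{-\gamma},\qquad \gamma>1 .
\eeq
A \emph{quiet state} is a smooth stationary solution $u=0$,
$v=\bar v(x)$, in which the pressure has a constant value $\bar p$. We
ask how long a small perturbation of a quiet state remains smooth.

For constant entropy the answer is due to Lax \cite{Lax}: every
nonconstant periodic wave breaks, and a wave of fixed shape and
amplitude $\eps$ does so at a time of order $1/\eps$. Chen and Young
\cite{CY} extended Lax's Riccati equations to \eq{sys}, and proved
blowup when the initial compression exceeds a threshold set by the
inhomogeneity; see \cite{CPZ,CCZ} for stronger results of this type.
Small smooth perturbations of a nonconstant quiet state lie below the
threshold, and there is much evidence that they behave differently.
Weakly nonlinear asymptotics and computations indicate that reflection
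off the entropy field delays the shock, or suppresses it altogether
\cite{MRS,SR,HS,KR}. Temple and Young \cite{TY} obtained special
time-periodic solutions, and Qu and Xin \cite{QX} constructed weak
solutions near a constant state up to times of order $\eps^{-2}$. For
general smooth data, we know of no lower bound on the classical
lifespan beyond $1/\eps$, and of no blowup result close to a
nonconstant periodic quiet state in $C^\infty$. We settle both points.

Let $\bc(x)$ be the wavespeed of the quiet state, and put
\[
  a=\bc^{\,2},\qquad b=\log a,\qquad \om_*=2\pi\Big/\int_\T\frac{dx}{\bc}.
\]
We call $b$ the \emph{profile}. For the gas \eq{poly},
$b=\text{const}-S/\gamma$. The number $\om_*$ is the frequency with
which characteristics go around $\T$. The frequencies of linear sound
waves are the square roots of the periodic eigenvalues of
$-\pa_xa\pa_x$, which we label
\[
  0=\om_0<\om_{-1}\le\om_1<\om_{-2}\le\om_2<\cdots .
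\]
For an integer vector $\ell=(\ell_k)_{k\ne0}$ we write
$|\ell|=\sum|\ell_k|$ and $\ell\cdot\om=\sum\ell_k\om_k$.

\begin{defn}\label{def}
A profile is nonresonant if for every $M$ there is $B$ such that
\beq\label{NR}
  |\ell\cdot\om+j\,\om_*|\ge K^{-B}
\eeq
for all $K\ge2$, all $j\in\Z$, and all $\ell$ with $|\ell|\le M$
supported in $|k|\le K$, except when $j=0$ and $\ell_k+\ell_{-k}=0$ for
every $k$.
\end{defn}

Let $U=(v-\bar v,u)$, and let $I_k$ be the total action of the linear
modes $k$ and $-k$, defined in \eq{norm} below.

\begin{thm}\label{T1}
Consider a quiet state of \eq{sys} with nonresonant profile. For every
$N\ge1$ there are $s$, $\eps_0>0$ and $C$ such that, if $U(0)$ is
smooth and $\|U(0)\|_{H^s}\le\eps\le\eps_0$, then the solution is
smooth for $|t|\le\eps^{-N}$. For these times,
\[
  \|U(t)\|_{C^1}\le C\eps,\qquad
  \sum_{k\ge1}k^3\,|I_k(U(t))-I_k(U(0))|\le C\eps^{5/2}.
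\]
\end{thm}

Thus no shock forms, and the energy in each overtone is nearly
constant, as in linear acoustics. Constant profiles are resonant, but
they are exceptional. Let $\chi_0,\chi_1,\dots$ be the functions
$1,\cos x,\sin x,\cos 2x,\dots$, and let $\xi_i$ be independent and
uniformly distributed in $[-1,1]$.

\begin{thm}\label{T2}
For every real analytic $b_0$ on $\T$ and every $\delta>0$, the profile
\beq\label{rand}
  b=b_0+\delta\sum_{i\ge0}e^{-i}\,\xi_i\,\chi_i
\eeq
is almost surely nonresonant.
\end{thm}

For the $3\times3$ Euler system the entropy is part of the data. Given
a quiet state $(\bar p,0,\bar S)$ of the gas \eq{poly}, let $T_s(\eps)$
be the infimum of the forward lifespans over all smooth data with
\beq\label{ball}
  \|(p_0-\bar p,\;u_0,\;S_0-\bar S)\|_{H^s}\le\eps .
\eeq

\begin{cor}\label{C1}
If the profile of $\bar S$ is nonresonant, then for every $N$ there is
$s$ such that $T_s(\eps)\ge\eps^{-N}$ for all small $\eps$.
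\end{cor}

Our last theorem shows that the shock is only postponed.

\begin{thm}\label{T3}
For every quiet state of the gas \eq{poly}, every $s$ and every
$\eps>0$, we have $T_s(\eps)<\infty$. More precisely, there are smooth
data satisfying \eq{ball} for which $|u_x|+|v_x|$ becomes unbounded in
finite time, while $|p-\bar p|+|u|\le\eps$ up to that time. For
$\bar S$ in a residual subset of $C^\infty(\T)$, one can take
$S_0=\bar S$.
\end{thm}

In particular, no quiet state has a $C^\infty$ neighborhood of
shock-free solutions. We do not know whether one can take $S_0=\bar S$
for every nonresonant profile, and we do not treat entropy jumps.

The closest relative of Theorem \ref{T1} is Delort's theorem for
quasilinear Klein--Gordon equations on the circle, with almost every
mass \cite{Del}. System \eq{sys} has variable coefficients and no mass,
and our proof is different. We compare $U$ with a solution $V$ of a
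Galerkin system, which is controlled by a Birkhoff normal form as in
\cite{Bam,BG}. Since nearby solutions may separate, we steer $V$ toward
$U$ by a feedback on low modes, a device borrowed from data
assimilation \cite{AOT}. The high modes of $U-V$ are controlled in
$H^{-1/2}$ by conservation of wave action. Weak norms for high modes
were used with conditions like \eq{NR} in the semilinear results
\cite{BFG,BBGI}. Finally, the Riccati equations of \cite{CY} turn the
weak bound into a $C^1$ bound, at a cost which is polynomial in time.

Theorem \ref{T3} comes from the resonance
$\om_k-\om_{-k}=\om_n-n\om_*$, with $1\ll k\ll n$. A very small change
of entropy creates it, and we show that it makes characteristics
converge exponentially. Resonant transport terms were used to produce
growth of Sobolev norms in \cite{MM,LMMT}; here the growth is followed
up to blowup.

Sections 2 and 3 treat the linear waves and the Riccati equations.
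Sections 4 and 5 construct $V$ and estimate the error. Theorems
\ref{T1} and \ref{T2} are proved in Sections 6 and 7. Section 8 studies
the resonance, and Section 9 proves Theorem \ref{T3}. Section 10 gives
two further applications.

\section{Coordinates and linear waves}

We use the standard local theory \cite[Ch.~2]{Maj}: a smooth solution
exists for a short time, depends continuously on the data, and can be
continued as long as it is bounded in $C^1$ and $v$ is bounded away
from zero.

Put $w=v-\bar v$, and define $W(w,x)$ by $W_w=\bar p-p$, $W(0,x)=0$.
Then \eq{sys} reads
\[
  U_t=X(U)\equiv\big(u_x,(W_w)_x\big),
\]
with energy $H=\int(u^2/2+W)\,dx$. The linearization $LU=(u_x,(aw)_x)$
is skew for the inner product with norm
$\|U\|_a^2=\int(a|w|^2+|u|^2)\,dx$, and $X=L\nabla H$ for this inner
product. The unweighted bilinear $L^2$ pairing is written
$\la\cdot,\cdot\ra$.

Let $\varphi_k$ be real orthonormal eigenfunctions,
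$-(a\varphi_k')'=\om_k^2\varphi_k$. In the travel time coordinate
$\tau=\om_*\int_0^xdx/\bc\in\T$, the function $\sqrt{\bc}\,\varphi_k$
solves Hill's equation with potential
$(\sqrt{\bc})_{\tau\tau}/\sqrt{\bc}$. The classical asymptotics
\cite[Ch.~4]{Eas} give, as $k\to\infty$,
\begin{gather}
  \om_{\pm k}=k\om_*+\frac mk+O(k^{-2}),\qquad
  m=\frac1{16\pi}\int\frac{\bc_x^{\,2}}{\bc}\,dx,\label{om}\\
  \sqrt{\bc}\,\varphi_{\pm k}
   =\sqrt{\om_*/\pi}\,\cos(k\tau-\tau_{\pm k})+O(k^{-1}),\label{phi}
\end{gather}
for some phases $\tau_{\pm k}$. Formula \eq{phi} may be differentiated
once, with error $O(1)$. These estimates are uniform for $b$ bounded in
$C^4$. For a smooth profile, $\om_k-\om_{-k}$ decays faster than any
power of $k$. Note that $m>0$ unless $b$ is constant.

For $k\ne0$ put $E_k=2^{-1/2}(\varphi_k'/(i\om_k),\varphi_k)$, so that
$LE_k=i\om_kE_k$. Choose $E_0$ so that $E_0,\bar E_0$ are an
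orthonormal basis of $\ker L$. A real $U$ can be written as
$\sum_{k\in\Z}(z_kE_k+\bar z_k\bar E_k)$, and the equations become
$\dot z_k=i\om_k\,\pa H/\pa\bar z_k$. We set
\beq\label{norm}
  I_k=\frac{|z_k|^2}{\om_k}+\frac{|z_{-k}|^2}{\om_{-k}},\qquad
  \|U\|_s^2=|z_0|^2+\sum_{k\ge1}k^{2s+1}I_k .
\eeq
Since $L$ is elliptic, $\|\cdot\|_s$ is equivalent to the $H^s$ norm
for every real $s$. We denote by $\Pi_K$ the projection onto the modes
$|k|\le K$.

\section{Riccati equations for gradients}

We first recall the equations of \cite{CY}, normalized so that the
gradient variables vanish at the quiet state. Use the coordinates
$h=\int_v^{\bar v(x)}c\,dv$ and $\mu=x$, in which $p_h=c$, and write
$\pa_\pm=\pa_t\pm c\,\pa_x$. With $A_\pm=(u\pm h)_x$, system \eq{sys}
gives
\beq\label{ri}
  \pa_\pm(u\pm h)=-p_\mu,\qquad
  \pm h_x=\frac{A_\pm}2+\frac{\pa_\pm h}{2c}.
\eeq
Differentiate the first equation in $x$, and eliminate $h_x$ by the
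second. The terms containing $\pa_\pm h$ are absorbed by the variables
\[
  y_\pm=\sqrt c\,A_\pm\pm J,\qquad J=\int_0^h\frac{c_\mu}{2\sqrt c}\,dh,
\]
and, with $a_2=c_h/(2\sqrt c)$, we obtain
\beq\label{ric}
  \pa_\pm y_\pm=\psi_\pm\equiv
  -a_2(y_\pm\mp J)^2\mp c_\mu(y_\pm\mp J)+cJ_\mu-\sqrt c\,p_{\mu\mu}.
\eeq
Here $\psi_\pm$ is a function of $(y_\pm,h,x)$. The second equation in
\eq{ri} also gives
\beq\label{lin}
  \pa\psi_\pm/\pa y_\pm=-c_hA_\pm\mp c_\mu=\pa_\pm\log c\mp2c_x,
\eeq
where $c_x=c_hh_x+c_\mu$.

\begin{lem}\label{Lblow}
Assume $p_{vv}>0$, and let $d_0>0$. Suppose that at some time $t_0$,
$y_+$ or $y_-$ is less than $-d_0$ somewhere, and that
$\|U(t_0)\|_\infty$ is small enough in terms of $d_0$. Then the
gradient blows up in finite time, and until then
$\|U\|_\infty\le C(d_0)\|U(t_0)\|_\infty$.
\end{lem}

\begin{proof}
The functions $p_\mu$, $p_{\mu\mu}$, $J$ and $J_\mu$ vanish at $h=0$. By
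\eq{ri}, $\|U\|_\infty$ grows at most by a factor $Ce^{C(t-t_0)}$. By
\eq{ric},
\[
  \pa_\pm(\bc\,y_\pm)=-a_2\bc\,y_\pm^2+O(|h|)(1+|y_\pm|),
\]
and $a_2>0$. Along the characteristic through the given point the
quadratic term dominates, and it forces blowup within a time $C/d_0$.
\end{proof}

Next we compare a solution $U$ with an approximate solution $V$, which
satisfies $V_t=X(V)+f$. Superscripts indicate where a quantity is
evaluated.

\begin{lem}\label{Lcomp}
Let $U,V$ be small in $L^\infty$, with $\|V\|_{C^2}\le1$, and put
$e=U-V$. Suppose that $\theta_\pm>0$, that $\theta_\pm$, $1/\theta_\pm$
and $\pa_x\theta_\pm$ are bounded, and that
\beq\label{dens}
  \pa_t\theta_\pm\pm(c^V\theta_\pm)_x=-\beta_\pm\theta_\pm .
\eeq
Then along the characteristics of $U$, the functions
$Z_\pm=(y_\pm^U-y_\pm^V)/(c^V\theta_\pm^2)$ satisfy
\beq\label{Z}
  \pa_\pm Z_\pm=2\beta_\pm Z_\pm-a_2^Uc^V\theta_\pm^2\,Z_\pm^2
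   +O(\varpi)(1+|Z_\pm|),
\eeq
where $\varpi=\|e\|_\infty+\|f\|_{C^1}$. Moreover
$\cM=\max_\pm\|Z_\pm\|_\infty$ satisfies
\beq\label{M}
  \cM/C\le\|e\|_{C^1}\le C(\cM+\|e\|_\infty).
\eeq
\end{lem}

\begin{proof}
Identities \eq{ric} and \eq{lin} hold for $V$ up to $O(\|f\|_{C^1})$.
Replacing the characteristics of $V$ by those of $U$ costs
$O(\|e\|_\infty)$. Since $\psi_\pm$ is quadratic in $y_\pm$, the
difference $D=y^U_\pm-y^V_\pm$ satisfies
\[
  \pa_\pm D=(\pa_\pm\log c^V\mp2c^V_x)D-a_2^UD^2+O(\varpi)(1+|D|).
\]
By \eq{dens}, $\pa_\pm\log\theta_\pm=\mp c^V_x-\beta_\pm+O(\varpi)$,
and \eq{Z} follows. The definition of $y_\pm$ gives \eq{M}.
\end{proof}

\section{The Galerkin system}

On the range of $\Pi_K$, the vector field $\Pi_KX$ is Hamiltonian, with
the restriction of $H$ as its Hamiltonian. To a monomial
$z^\alpha\bar z^{\alpha'}$ we associate
$\ell=(\alpha_k-\alpha'_k)_{k\ne0}$. We group the nonzero modes into
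\emph{blocks}. These are the pairs $\{k,-k\}$, except in Sections 8 and
9, where two of the pairs are split into singletons. We call $\ell$
\emph{trivial} if its sum over each block is zero.

In this section $M$, $B$ and $K$ are given, $\ell$ is as in
Definition~\ref{def}, and we use \eq{NR} only with $K^{-B}/2$ on the
right. We take $s\ge4$ and $V=\Pi_KV$ small in $H^s$. The essential
point is that the exponent $\sigma$ below depends only on $M$ and $B$,
and \emph{not on $s$}. Constants $C$ may depend on $s$, but not on $K$.

\begin{lem}\label{Lnf}
Suppose \eq{NR} holds for $j=0$ and nontrivial $\ell$. There are a
polynomial map $\Phi$ of degree less than $M$, which preserves $z_0$,
and a vector field $\cN$, whose Hamiltonian is a real polynomial
containing only monomials with trivial $\ell$, such that
$\Phi(0)=\cN(0)=0$ and
\begin{gather*}
  \|d\Phi(V)-\mathrm{Id}\|_{s\to s}+\|d\cN(V)-L\|_{s\to s}
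    \le CK^\sigma\|V\|_s,\\
  \|d\Phi(V)\,\Pi_KX(V)-\cN(\Phi(V))\|_s\le CK^\sigma\|V\|_s^M .
\end{gather*}
The flow of $\cN$ conserves $z_0$ and the total action of each block.
\end{lem}

\begin{proof}
Call a homogeneous polynomial field $P$ of degree $d$ \emph{admissible}
if $\|P(V)\|_s\le CK^{\sigma'}\|V\|_s^d$ for some $\sigma'$ independent
of $s$. Since $H^s$ is an algebra and $\|L\Pi_K\|_{s\to s}\le CK$, the
Taylor terms of $\Pi_KX$ are admissible, and its Taylor remainder of
order $M$ is $O(K\|V\|_s^M)$. By polarization, compositions and
commutators preserve admissibility.

The rotations $z_k\mapsto e^{i\vartheta_k}z_k$ preserve $\|\cdot\|_s$
and the Poisson bracket. The part of a Hamiltonian with a given $\ell$
is a Fourier coefficient with respect to these rotations, so its field
obeys the same bound as the whole field. There are $O(K^M)$ values of
$\ell$. Hence dividing each nontrivial part by $i\,\ell\cdot\om$, and
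summing, preserves admissibility.

This operation solves the homological equation of the Birkhoff
procedure. We apply it in degrees $3,\dots,M$, at the level of formal
series. The result is a formal Poisson map, with admissible terms,
which conjugates $\Pi_KX$ to a field $\cN$ of the stated form, up to
terms of degree at least $M$. Let $\Phi$ be its Taylor polynomial of
degree $M-1$. The error consists of finitely many admissible terms of
degree at least $M$, together with the Taylor remainder. Finally, $z_0$
is conserved by every Hamiltonian field, since $\om_0=0$, and monomials
with trivial $\ell$ commute with the block actions.
\end{proof}

\begin{lem}\label{Ldens}
Suppose \eq{NR} holds for $j\ne0$. There are real functions
$\theta_\pm(V,x)$, polynomial in $V$, such that
\begin{gather*}
  \|\theta_\pm-\om_*/\bc\|_{C^1}\le CK^\sigma\|V\|_s,\qquad
  \|d\theta_\pm(V)g\|_\infty\le CK^\sigma\|g\|_s,\\
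  \|d\theta_\pm(V)\,\Pi_KX(V)\pm(c^V\theta_\pm)_x\|_\infty
   \le CK^\sigma\|V\|_s^M .
\end{gather*}
\end{lem}

\begin{proof}
We seek $Y=\tau+\sum_{1\le d<M}Y_d$, with $Y_d$ periodic in $x$ and
homogeneous of degree $d$ in $V$, such that $dY\,\Pi_KX\pm c^VY_x$ is
independent of $x$ up to terms of degree $M$. In degree $d$ this
prescribes $dY_d\,LV\pm\om_*\pa_\tau Y_d$ in terms of the lower degrees,
modulo functions of $V$ alone. The operator multiplies
$z^\alpha\bar z^{\alpha'}e^{ij\tau}$ by $i(\ell\cdot\om\pm j\om_*)$, and
we only have to invert it for $j\ne0$. We have
$\|E_k\|_{C^r}\le CK^{r+1}$. By induction, the coefficient of each
monomial in $Y_d$ is bounded in $H^r(\T)$ by $CK^{\sigma(r,d)}$. There
are $O(K^d)$ monomials, and $|z_k|\le C\|V\|_s$. So $\theta_\pm=Y_x$ has
the required properties.
\end{proof}

\section{Wave action and the error}

We write $|e|_*=\|e\|_{-1/2}$. Unlike the energy, the action of a short
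wave is almost conserved in a time dependent medium. The next lemma
expresses this.

\begin{lem}\label{LQ}
For each integer $R\ge2$ there are $R'$ and real symmetric operators
$Q=Q(V)$, depending smoothly on small $V\in C^{R'}$, such that
\begin{gather}
  |e|_*^2/C\le\la Qe,e\ra\le C|e|_*^2,\qquad
  |\la dQ[f]e,e\ra|\le C\|f\|_{C^{R'}}|e|_*^2,\label{Q1}\\
  \|e\|_{-R}\le C\|Qe\|_{1-R},\qquad
  \|(Qe)_x\|_{L^3}\le C\|e\|_{L^3},\label{Q2}\\
  \big|\la dQ[X(V)]e,e\ra+2\la Qe,dX(V)e\ra\big|\le C\|e\|_{-R}^2 .
  \label{Q3}
\end{gather}
\end{lem}

\begin{proof}
We first work with formal series $\sum_{j\le j_0}q_j\pa_x^j$,
multiplied by the Leibniz rule. The $q_j$ are real $2\times2$ matrices,
each a smooth function of $x$ and of finitely many derivatives of $V$.
Let $\cD$ be the time derivative of such coefficients, computed from
$V_t=X(V)$. With $c=c^V$,
\[
  \cA\equiv dX(V)=\mathcal J\begin{pmatrix}c^2&0\\0&1\end{pmatrix},
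  \qquad \mathcal J=\begin{pmatrix}0&1\\1&0\end{pmatrix}\pa_x .
\]
We decouple the two families as in \cite{Tay}. A change of unknown $P$
replaces $\cA$ by $(P\cA+\cD P)P^{-1}$. The choice
$P=\left(\begin{smallmatrix}c&1\\-c&1\end{smallmatrix}\right)$ makes the
leading term $\mathrm{diag}(c,-c)\pa_x$. A further change
$1+q\,\pa_x^{-j-1}$, with $j\ge0$, adds $[q,\mathrm{diag}(c,-c)]$ to the
coefficient of $\pa_x^{-j}$ and does not affect higher orders. So the
off-diagonal terms can be removed one at a time.

For the resulting $P$, the series $\Sigma=P^{-1}\mathrm{diag}(1,-1)P$
satisfies $\cD\Sigma=[\cA,\Sigma]$. Since
$\cA^*\mathcal J^{-1}=-\mathcal J^{-1}\cA$, the series
$\mathcal Q=\mathcal J^{-1}\Sigma$ satisfies
\beq\label{formal}
  \cD\mathcal Q+\mathcal Q\cA+\cA^*\mathcal Q=0 .
\eeq
Its leading term is $\mathrm{diag}(c,1/c)\,\pa_x^{-1}$.

Keep the terms of $\mathcal Q$ of order at least $-2R$, and replace
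$\pa_x^j$ by the Fourier multiplier $i\,\mathrm{sgn}(l)(il)^j$, set to
zero at the wavenumber $l=0$. The factor $i\,\mathrm{sgn}(l)$ is locally
constant, so the symbolic calculus of these operators is again the
Leibniz rule. Hence the resulting operator, and also its symmetric part
$Q_1$, satisfy \eq{formal} up to an operator of order $-2R$. The
principal symbol of $Q_1$ is $\mathrm{diag}(c,1/c)/|l|$. By
G\aa rding's inequality and interpolation,
$Q=Q_1+C'(1-\pa_x^2)^{-R-1/2}$ satisfies \eq{Q1} if $C'$ is large. It
also satisfies \eq{Q3}.

By \eq{Q1} and elliptic regularity, $Q:H^{R-1}\to H^R$ is an
isomorphism, and duality gives the first bound in \eq{Q2}. The second
holds because the Hilbert transform is bounded on $L^3$. Only finitely
many derivatives of $V$ enter these estimates.
\end{proof}

We also need the inequalities
\beq\label{interp}
  \|e\|_\infty\le C\|e\|_{C^1}^{3/4}|e|_*^{1/4},\qquad
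  \|e\|_{L^3}^3\le C\|e\|_{C^1}|e|_*^2 .
\eeq
The first follows from $H^{5/8}\subset L^\infty$. For the second, let
$e_j$ be the Littlewood--Paley pieces of $e$, and put
$e^\sharp=\sup_j2^{-j/2}|e_j|$. Then $\|e^\sharp\|_{L^2}\le C|e|_*$, and
\[
  |e|\le C\sum_j\min\big(2^{j/2}e^\sharp,\,2^{-j}\|e\|_{C^1}\big)
  \le C(e^\sharp)^{2/3}\|e\|_{C^1}^{1/3}.
\]

We now fix the parameters. Given $N$, $M$ and $B$, take
$\sigma\ge B+1$ as in Section 4, and put
\[
  T=\eps^{-N},\qquad\Lambda=\eps^{-1/(8\sigma)},\qquad
  K=\lfloor\Lambda^4\rfloor,\qquad\eta=\Lambda^{-s}.
\]
Thus $K^\sigma\le\eps^{-1/2}$ and $\Lambda^2\le T$. Choose $R$ with
$\Lambda^{2R-1}\ge T$, and take $Q$ and $R'$ from Lemma~\ref{LQ}. Next
choose $s>2R'+4$ large, and finally choose $\eps$ small. Since
$\eta=\eps^{s/(8\sigma)}$, we may assume finitely many inequalities
$\eta\le\eps^{C}$, provided $C$ does not depend on $s$.

Given a smooth solution $U$, we define $V=\Pi_KV$ by the ordinary
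differential equation
\beq\label{model}
  V_t=\Pi_KX(V)+g,\qquad
  g=C_g\,\Pi_\Lambda\,\mathrm{diag}(1/a,1)\,Q(V)e,\qquad e=U-V,
\eeq
where $C_g$ is a large constant. Thus $V_t=X(V)+f$, with $f=g-r$ and
$r=(1-\Pi_K)X(V)$. We work on intervals $[0,t_0]\subset[0,T]$ on which
\beq\label{boot}
  \|V\|_s\le C_*\eps,\qquad|e|_*\le\eta^{3/2},\qquad\|e\|_{C^1}\le C_*,
\eeq
for a fixed $C_*$. On such an interval $\|e\|_\infty$ is small by
\eq{interp}, and
\beq\label{rg}
  \|r\|_{C^{R'}}\le CK^{R'+2-s}\le\eta^2,\qquad
  \|g\|_s\le C\Lambda^s|e|_*\le C\eta^{1/2}.
\eeq
Also $\|g\|_{C^1}\le C\Lambda^2|e|_*$, so that
\beq\label{varpi}
  \varpi\le C\big(\|e\|_{C^1}^{3/4}|e|_*^{1/4}+T|e|_*+\eta^2\big).
\eeq
When Lemma \ref{Lnf} applies, $\zeta=\Phi(V)$ satisfies
\beq\label{zeta}
  \|\zeta-V\|_s\le C\eps^{3/2},\qquad
  \|\zeta_t-\cN(\zeta)\|_s\le C\eps^{M-1/2}.
\eeq

\begin{lem}\label{Llow}
Assume \eq{boot} and $|e(0)|_*\le C\eta^2$. Then, with $C_1$
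independent of $s$,
\[
  |e(t)|_*\le CT\eta^2\exp\Big(C_1\int_0^t\|e\|_{C^1}\,dt\Big).
\]
\end{lem}

\begin{proof}
We have $e_t=dX(V)e+\pa_xO(|e|^2)+r-g$. By \eq{Q2} and \eq{interp}, the
pairing of the quadratic term with $Qe$ is at most
$C\|e\|_{C^1}|e|_*^2$. Since $\Pi_\Lambda$ is orthogonal for
$\|\cdot\|_a$, we have $\la Qe,g\ra=\|g\|_a^2/C_g$. Therefore
\[
  \frac d{dt}\la Qe,e\ra\le C\|e\|_{-R}^2-\frac2{C_g}\|g\|_a^2
  +C\big(\|f\|_{C^{R'}}+\|e\|_{C^1}\big)|e|_*^2+C\eta^2|e|_*,
\]
with $C$ independent of $s$ and $C_g$. Split $\mathrm{diag}(1/a,1)Qe$ at
the frequency $\Lambda$. By \eq{Q1} and \eq{Q2},
\[
  \|e\|_{-R}\le C\|g\|_a/C_g+C\Lambda^{1/2-R}|e|_* .
\]
If $C_g$ is large, the first two terms above therefore add up to at
most $C|e|_*^2/T$. By \eq{rg}, $\|f\|_{C^{R'}}\le1/T$. Gronwall's
inequality completes the proof.
\end{proof}

\section{Long time existence}

The estimates of Sections 3--5 now close.

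\pf{Theorem \ref{T1}}
By reversibility it suffices to take $t\ge0$. We may assume that $N$ is
an integer. Let $M=N+2$ and $V(0)=\Pi_KU(0)$, so that
$\|e(0)\|_{C^1}\le\eta^2$. Choose $C_*\ge1$ with
$\|V(0)\|_s\le C_*\eps/2$. Consider the largest interval in $[0,T]$ on
which $U$ is smooth, \eq{boot} holds, and $\|e\|_{C^1}\le\eta$. We
improve each of these bounds.

Since $\cN$ conserves $z_0$ and all the $I_k$, \eq{zeta} gives
$\|V\|_s\le C_*\eps/2+C\eps^{3/2}$, and
\beq\label{act}
  \sum_kk^{2s+1}|I_k(\zeta(t))-I_k(\zeta(0))|
  \le CT\eps^{M+1/2}=C\eps^{5/2}.
\eeq
Since $T\eta\le1$, Lemma \ref{Llow} gives $|e|_*\le CT\eta^2$.

Now apply Lemma \ref{Lcomp} with the functions $\theta_\pm(V(t),x)$ of
Lemma \ref{Ldens}. For these,
$|\beta_\pm|\le CK^\sigma(\eps^M+\eta^{1/2})\le1/T$. Also
$\cM\le C\eta\le1/T$. Integrating \eq{Z}, we get
$\cM\le C(\eta^2+T\sup\varpi)$. By \eq{M} and \eq{varpi}, the number
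$\Xi=\sup_t\|e\|_{C^1}$ satisfies
\[
  \Xi\le CT\,\Xi^{3/4}(T\eta^2)^{1/4}+CT^3\eta^2,
  \qquad\text{so that}\qquad\Xi\le CT^5\eta^2 .
\]
If $\eta\le T^{-6}$, all the bounds have been improved. As $U$ is
bounded in $C^1$, the interval is $[0,T]$. Finally
$\|U-\zeta\|_1\le C\eps^{3/2}$, so \eq{act} implies the estimate for
$I_k(U)$.
\done

\pf{Corollary \ref{C1}}
Repeat the proof for the quiet state $(\bar p,0,S_0)$. By the min-max
principle, its frequencies differ from those of $\bar S$ by
$O(\eps|k|)$, and $\om_*$ changes by $O(\eps)$. We used \eq{NR} for one
value of $K$ only, and only $|j|\le CK$ matters. Since
$\eps K^{B+1}\le\eps^{1/2}$, the bound persists with $K^{-B}/2$ on the
right. The remaining constants depend on finitely many derivatives of
$S_0$, so they are uniform if the index in \eq{ball} is large enough.
\done

\section{Nonresonant profiles}

Put $F=\ell\cdot\om+j\om_*$. If the eigenvalues are simple, the
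derivative of $F$ with respect to the profile, in a direction $b_1$, is
\beq\label{dF}
  dF[b_1]=\tfrac12\la b_1,G/a\ra,\qquad
  G=j\om_*G_*+\sum\ell_k\om_kG_k,
\eeq
where $G_k=(a\varphi_k'/\om_k)^2$ and $G_*=\om_*\bc/(2\pi)$. By
\eq{phi}, $G_k\to G_*$ weakly as $|k|\to\infty$. The perturbations in
\eq{rand} are exponentially small at high wavenumbers, so we must show
that $G$ is detected by low wavenumbers. We use the classical third
order equation for squared eigenfunctions \cite{GD}.

Let $\cB=\bc^{-1}\pa_x\bc^{-1}$ and $\cC=-\frac14\pa_x^3$; both are
skew. Put $\nu_k=\om_k^{-2}$ and $\nu_*=0$. Since
$(a\varphi_k')''=-\om_k^2\varphi_k'$, we have
\beq\label{len}
  \cB G_k=\nu_k\,\cC G_k,
\eeq
and this also holds for the index $*$. Define a formal series
$g=\sum\nu^ig_i$ by $g_0=\bc$ and
\[
  g^2/a=1-\tfrac\nu4\,(2gg''-g'^2).
\]
Differentiation gives $\cB g_{i+1}=\cC g_i$. By induction, $g_i$ is
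$(-a/4)^i\pa_x^{2i}\bc$ plus a smooth function of lower derivatives of
$\bc$. We call an analytic profile \emph{regular} if all its
eigenvalues are simple and the $g_i$ are linearly independent.

\begin{lem}\label{Lreg}
Let $b$ be given by \eq{rand}, and let $b_1$ be analytic. Almost
surely, $b+\lambda b_1$ is regular for every real $\lambda$.
\end{lem}

\begin{proof}
If $g_r$ is a combination of $g_0,\dots,g_{r-1}$, then $\bc$ solves an
ODE of order $2r$ with $r$ parameters. Counting $\lambda$, the first
$3r+2$ of the $\xi_i$ then lie in a smooth image of an open subset of
$\mathbb R^{3r+1}$. This has probability zero.

Near a profile with a double eigenvalue, with eigenfunctions $\varphi$
and $\tilde\varphi$, the two eigenvalues are those of a smooth
symmetric $2\times2$ matrix. The differential of its traceless part is
given by $a(\varphi'^2-\tilde\varphi'^2)/2$ and
$a\varphi'\tilde\varphi'$, which are linearly independent. So locally
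the eigenvalue is double only if two of the $\xi_i$ lie on a smooth
curve, parametrized by $\lambda$ and determined by the other $\xi_i$.
This too has probability zero.
\end{proof}

\begin{lem}\label{Ltrans}
Fix a regular profile and integers $r,k_1\ge1$. There are a finite set
$\mathcal F$ of analytic functions and a constant $C$ with the following
property. Let $G$ be as in \eq{dF}, with real $j$ and $\ell_k$. Suppose
that at most $r$ of the $\ell_k$ are nonzero, all with $|k|\le K$, and
that $\ell_k\in\Z\cap[-r,r]$ for $|k|>k_1$. Then each of the numbers
\[
  |j|,\qquad|\ell_k|\quad(|k|\le k_1),\qquad
  |\ell_k+\ell_{-k}|\quad(k>k_1)
\]
is at most $CK^{3r}\max_{h\in\mathcal F}|\la h,G\ra|$.
\end{lem}

\begin{proof}
Let $h_0$ be analytic and orthogonal to $g_0,\dots,g_{r-1}$. If
$\la h_i,g_0\ra=0$, we can solve $\cB\tilde h=h_i$ with $\tilde h$
periodic and analytic, and we set $h_{i+1}=\cC\tilde h$. Then
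$\la h_{i+1},g_l\ra=\la h_i,g_{l+1}\ra$, so the chain continues up to
$h_r$. By \eq{len}, $\la h_i,G_k\ra=\nu_k\la h_{i+1},G_k\ra$. Hence for
a polynomial $P=\sum_{i\le r}P_i\nu^i$, the function
$h_P=\sum P_ih_{r-i}$ satisfies
\beq\label{hP}
  \la h_P,G_k\ra=P(\nu_k)\,\la h_r,G_k\ra
\eeq
for all indices, including $*$.

Given a target, which is $*$, a single mode, or a pair $\{k,-k\}$, let
$P$ be the monic polynomial whose roots are the nodes $\nu$ of all the
other indices in $\{*\}\cup\mathrm{supp}\,\ell$. Its coefficients are
bounded, and by \eq{hP} only the target contributes to $\la h_P,G\ra$.
By \eq{om}, nodes which are not in the same pair are at least
$K^{-3}/C$ apart.

Since the $g_i$ are independent, there is a chain with
$\la h_r,G_*\ra=1$. The target $*$ then gives the bound for $|j|$. For
the target $\{k,-k\}$, we have $\la h_r,G_{\pm k}\ra\to1$, and by
\eq{om}, $P(\nu_{-k})/P(\nu_k)\to1$ as $k\to\infty$, uniformly in the
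other nodes. So there is $k_0\ge k_1$ such that for $k>k_0$,
\[
  |\la h_P,G\ra|\ge\om_k|P(\nu_k)|\,\big(|\ell_k+\ell_{-k}|-\tfrac12\big).
\]
This proves the claim for these pairs.

For each of the finitely many $|k|\le k_0$ we bound $|\ell_k|$ by taking
the single mode $k$ as target; here $\nu_k\ne\nu_{-k}$. We need a chain
with $\la h_0,G_k\ra\ne0$, which exists unless
$G_k=\sum_{i\le d}q_ig_i$ with $d<r$ and $q_d\ne0$. In that case
\eq{len} shows that $G_k-\nu_k\sum q_ig_{i+1}$ lies in
$\ker\cB=\mathbb Rg_0$, contrary to independence. Let $\mathcal F$
consist of the members of all these chains.
\end{proof}

\pf{Theorem \ref{T2}}
Fix $M$, and let $(\ell,j)$ be as in Definition \ref{def}. We may assume
$|j|\le CK$, so that $\|G/a\|_{L^1}\le CK$. Almost surely the profile
is regular, and then $|\la ah,G/a\ra|\ge K^{-3M}/C$ for some
$h\in\mathcal F$. The Fourier coefficients of $ah$ decay exponentially.
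Hence $|\la\chi_i,G/a\ra|\ge K^{-3M}/C$ for some $i\le C\log K$. By
\eq{dF}, there is almost surely an integer $B_1$ such that, for all
$K\ge2$ and all $(\ell,j)$,
\beq\label{slope}
  |\pa F/\pa\xi_i|\ge K^{-B_1}\quad\text{for some }i\le K^{B_1}.
\eeq

Now fix all variables except $\xi_i$. The sum of the first $d\le2K+1$
eigenvalues is the minimum of $\sum\int a\phi_l'^2$ over orthonormal
families $\phi_1,\dots,\phi_d$, and we may restrict to
$\sum\int\phi_l'^2\le CK^3$. As a function of $\xi_i$, this sum is
therefore Lipschitz and semiconcave, with constants $CK^3$. Taking
differences and square roots, we see that $\pa F/\pa\xi_i$ has total
variation at most $CK^6$ on $[-1,1]$. Here $C$ is deterministic.

Fix an integer $B_1$. Divide $[-1,1]$ into $O(K^{6+B_1})$ intervals,
inside each of which $\pa F/\pa\xi_i$ varies by at most $K^{-B_1}/2$.
If $|\pa F/\pa\xi_i|\ge K^{-B_1}$ somewhere inside an interval, then $F$
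is monotone there, with slope at least $K^{-B_1}/2$ in size. Thus
\[
  \mathbb P\big(|F|\le K^{-B},\ |\pa F/\pa\xi_i|\ge K^{-B_1}\big)
  \le CK^{6+2B_1-B}.
\]
There are $O(K^{M+1+B_1})$ triples $(\ell,j,i)$. For $B=M+3B_1+9$ the
total probability is summable in $K$. Apply the Borel--Cantelli lemma
for each $B_1$. By \eq{slope}, almost surely \eq{NR} holds for some $B$
and all large $K$. It then holds for all $K\ge2$ with a larger $B$.
\done

\section{A resonance with the characteristics}

In this section and the next the gas is polytropic, with $\bar p$
fixed, so that the profile determines the entropy. For $k<n$, define
$\ell^0$ by $\ell^0\cdot\om=\om_n-\om_k+\om_{-k}$, and put
\[
  F^0=\ell^0\cdot\om-n\om_* .
\]
We split the pairs $\{k,-k\}$ and $\{n,-n\}$ into singleton blocks.

\begin{lem}\label{Lres}
Let $b_0$ be analytic and nonconstant, and let $A$ be a large integer.
For all large $k$, and $n=k^{A+1}$, there is a regular profile $b_*$
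with $\|b_*-b_0\|_{C^{A-1}}\le C/k$ and $F^0=0$, which has the following
property. For every $M$ there is $B$ such that \eq{NR} holds, except
when $j=-qn$ and $\ell-q\ell^0$ is trivial for some integer $q$.
\end{lem}

\begin{proof}
Consider $b_0+\lambda\cos2k\tau$ for $0\le\lambda\le k^{-A}$, where
$\tau$ is the coordinate belonging to $b_0$. On this segment
$\om_n-n\om_*$ is positive and of order $k^{-A-1}$, by \eq{om}. At
$\lambda=0$ the gap $\om_k-\om_{-k}$ is much smaller than this, so
$F^0>0$. By \eq{phi}, the matrix $\int a\cos(2k\tau)\varphi_i'\varphi_l'$,
with $i,l=\pm k$, has eigenvalues $\pm\frac12k^2\om_*^2(1+o(1))$. It
gives the first order splitting of $\om_{\pm k}^2$, with an error
$O(\lambda^2k^4)$. So at $\lambda=k^{-A}$ the gap is of order $k^{1-A}$,
and $F^0<0$. By Lemma \ref{Lreg}, an arbitrarily small translate of the
segment consists of regular profiles. One of them, $b_2$, has $F^0=0$.

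By Lemma \ref{Ltrans}, $dF^0[b_1]\ne0$ at $b_2$ for some analytic $b_1$.
For small $\delta$, the implicit function theorem gives a small
$\lambda(\xi)$ such that $F^0$ vanishes at
\[
  b=b_2+\delta\sum e^{-i}\xi_i\chi_i+\lambda(\xi)\,b_1 .
\]
The first and second derivatives of $\lambda$ in each $\xi_i$ are
uniformly bounded, and $b$ is almost surely regular. In the formula for
$\pa F/\pa\xi_i$, the pair $(\ell,j)$ is now replaced by
$(\ell-t\ell^0,j+tn)$, where $t=dF[b_1]/dF^0[b_1]=O(K)$. Put $q=\ell_n$.
Either $|\ell_n-t|\ge1/(2n)$, or the new pair differs by at most $1/2$
in each entry from the integer pair $(\ell-q\ell^0,j+qn)$. Unless
$(\ell,j)$ is one of the stated exceptions, Lemma \ref{Ltrans} with
$k_1=n$ and $r=M+3$ gives \eq{slope} in both cases. The rest of the
proof of Theorem \ref{T2} is unchanged, so almost every such $b$ can
serve as $b_*$.
\end{proof}

We fix $b_1$ with $dF^0[b_1]\ne0$ at $b_*$. For the profiles
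$b_*+\lambda b_1$, with $\lambda$ small, we construct an approximate
solution built on the modes $\mathcal S=\{k,-k,n\}$. Let
$\vartheta=(\vartheta_i)_{i\in\mathcal S}\in\T^3$, and seek
\[
  V^a=(\Psi_x,\ \Omega\cdot\pa_\vartheta\Psi),\qquad
  \Psi=2\eps\sum_{i\in\mathcal S}\varphi_i\cos\vartheta_i
   +\sum_{2\le d<M}\eps^d\Psi_d(\vartheta,x),
\]
with $\Omega_i=\om_i+O(\eps^2)$ a real polynomial in $\eps^2$. The
equation to be solved is
$(\Omega\cdot\pa_\vartheta)^2\Psi=W_w(\Psi_x,x)_x$. We take $\Psi_d$ to
be a combination of the $\cos(\ell\cdot\vartheta)$ with $|\ell|\le d$
and $|\ell|\equiv d$ mod $2$, with real coefficients of mean zero in
$x$. To find a coefficient we must invert
$-\pa_xa\pa_x-(\ell\cdot\om)^2$. By Lemma \ref{Lres} this is possible
unless $\ell\cdot\vartheta=\pm\vartheta_i$. In that case the kernel is
spanned by $\varphi_i$, and the solvability condition determines the
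next term of $\Omega_i$. Thus
\beq\label{Va}
  \Omega\cdot\pa_\vartheta V^a=X(V^a)+O(\eps^M)
  \quad\text{in every }H^r,
\eeq
the $z_0$ component of $V^a$ is zero, and everything is smooth in
$\lambda$.

As in Lemma \ref{Ldens}, we next find
$Y=\tau+\sum_{d=1}^3\eps^dY_d(\vartheta,x)$ by dividing by
$i(\ell\cdot\om+j\om_*)$. We leave untouched the terms with
$(\ell,j)=(0,0)$ or $\pm(\ell^0,-n)$, which are the only ones whose
divisors vanish at $\lambda=0$. With $c$ evaluated on $V^a$, this gives
\beq\label{Y}
  (\Omega\cdot\pa_\vartheta+c\,\pa_x)Y=\om_*+\eps^2\tilde\om
  +\eps^3\,\mathrm{Re}\big(\Gamma e^{i(\ell^0\cdot\vartheta-n\tau)}\big)
  +O(\eps^4)
\eeq
in $C^1$, where $\tilde\om\in\mathbb R$ and $\Gamma\in\mathbb C$ are
smooth in $\lambda$.

\begin{lem}\label{LGamma}
If $A$ is large enough, and then $k$ is large enough, we have
$\Gamma\ne0$ at $\lambda=0$.
\end{lem}

\begin{proof}
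In this proof constants are independent of $k$, and exponents are
independent of $A$. Only a fixed number of derivatives of $b_*$ are
used. Put
\[
  \Delta=\om_k-\om_{-k}=\om_n-n\om_*\sim m/n .
\]

\emph{A formula for $\Gamma$.} Let
$\alpha_1=k\eps e^{-i\vartheta_k}$,
$\alpha_2=k\eps e^{i\vartheta_{-k}}$ and
$\alpha_3=\eps e^{i\vartheta_n}$. Among the monomials
$\eps^de^{i\ell\cdot\vartheta}$ with $|\ell|\le d$, we keep only the
products $\alpha_I=\prod_{i\in I}\alpha_i$. The others span an ideal,
and modulo this ideal our equations are exact, with
$\vartheta_i=\om_it$.

From now on $c$, $c_v$ and $\xi=Y-\om_*t$ denote the parts which do not
contain $\alpha_3$. Their coefficients are indexed by
$I\subset\{1,2\}$. With $\theta=\xi_x$,
\beq\label{cont}
  \pa_+\xi=0,\qquad\theta_t+(c\theta)_x=0 .
\eeq
The parts $\Psi^1$ and $Y^1$ which contain $\alpha_3$ satisfy
\[
  \Box\Psi^1\equiv\Psi^1_{tt}-(c^2\Psi^1_x)_x=0,\qquad
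  \pa_+Y^1+c_v\theta\,\Psi^1_x
   =\frac{\Gamma}{2k^2}\,\alpha_1\alpha_2\alpha_3\,e^{-in\tau}.
\]
For an expression $\phi=\alpha_3e^{-in\om_*t}\sum\alpha_I\phi_I(x)$, put
$[\phi]=\int\phi_{12}\,dx$. Since $F^0=0$, we have
$[\phi_t]=[\phi_x]=0$, and so $[\theta\pa_+\phi]=0$ by \eq{cont}. The
amplitude $P=\sqrt c\,e^{in\xi}\Psi^1$ has this form. Multiplying the
equation for $Y^1$ by $\theta e^{in\xi}$, we get
\beq\label{Gam}
  \pi k^{-2}\,\Gamma=-in\,[\mathsf gP]-[c^{-1/2}(c_v\theta^2)_xP],
  \qquad\mathsf g=c_vc^{-1/2}\theta^3 .
\eeq
By \eq{cont}, $\Box\xi=-\theta\pa_+c$. Hence $\Box\Psi^1=0$ is
equivalent to
\beq\label{amp}
  \theta\,\pa_+P=\frac i{2n}\,c^{-1/2}\,\Box(c^{-1/2}P).
\eeq
Applying $[\,\cdot\,]$ and integrating by parts, we obtain
\beq\label{mP}
  [\mathsf mP]=0,\qquad\mathsf m=c^{-1/2}\,\Box c^{-1/2}.
\eeq
Note that $\int\mathsf m_\emptyset\,dx=4\pi m$ is bounded below.

\emph{The coefficients.} The coefficients $w_1=\varphi_k'/k$ and
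$w_2=\varphi_{-k}'/k$ of $w$ are $O(k^r)$ in $C^r$. We have
$w_{12}=\pa_x\Psi_{12}$, where
$(-\pa_xa\pa_x-\Delta^2)\Psi_{12}=(W_{www}w_1w_2)_x$, so $w_{12}$ is
$O(k^r)$ in $H^r$. It follows that $\int\mathsf m_{12}\,dx=O(k^2)$.

Write $\theta=\varrho\,\om_*/\bc$ and $c=\bc\,\hat c$. Then
$\varrho_\emptyset=1$, the other $\varrho_I$ have mean zero in $\tau$,
and $\varrho_t+\om_*(\hat c\varrho)_\tau=0$. So the $j$th Fourier
coefficient of $\varrho_1$ is that of $\hat c_1$, multiplied by
$j\om_*/(\om_k-j\om_*)$. By \eq{om}, this factor is of exact order $k^2$
for $j=k$, and is $O(k)$ for all other $j$. Since $c_v<0$, \eq{phi}
shows that the $k$th Fourier coefficient of $\hat c_1$ is bounded away
from zero. The same argument applies to $\varrho_2$, with $j=-k$. Thus,
in $L^2$,
\[
  \varrho_1=q_1e^{ik\tau}+O(k),\qquad\varrho_2=q_2e^{-ik\tau}+O(k),
  \qquad k^2/C\le|q_i|\le Ck^2 .
\]
The equation
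\[
  -i\Delta\varrho_{12}+\om_*\pa_\tau
  (\varrho_{12}+\hat c_1\varrho_2+\hat c_2\varrho_1+\hat c_{12})=0
\]
gives $\|\varrho_{12}\|_{L^2}=O(k^2)$. Therefore
$\mathsf g_{12}=6q_1q_2\,\mathsf g_\emptyset+O(k^3)$ in $L^1$. As
$\mathsf g_\emptyset<0$,
\beq\label{g12}
  \Big|\int\mathsf g_{12}\,dx\Big|\ge k^4/C .
\eeq
The same equations bound $c_I$ and $\theta_I$ in each $C^r$ by a power
of $k$.

\emph{The amplitude.} By \eq{om}, the numbers $\om_n-\om_k$,
$\om_n+\om_{-k}$ and $n\om_*$ are at distance at least $1/(Cn)$ from all
the $\om_l$. The divisors used for $\xi$ are also at least $1/(Cn)$.
Hence $\|P_I\|_{L^2}\le Cn^{C_0}$ for an absolute integer $C_0$.

Let $\bar P_\emptyset$ and $\bar P_{12}$ be the means in $\tau$ of
$P_\emptyset$ and $P_{12}$. Let $P^\flat$ be what remains of $P$ when
these two means are removed. By \eq{phi}, $|\bar P_\emptyset|$ is
bounded above and below. Moreover,
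\[
  \pa_+(P-P^\flat)=i\Delta\,\bar P_\emptyset\,\alpha_3e^{-in\om_*t},
  \qquad\Delta=O(1/n).
\]
On the coefficients of $P^\flat$ the operator $\pa_+$ is triangular. Its
diagonal entries are $\om_*\pa_\tau$ plus $i\Delta$, $-i\om_{-k}$,
$i\om_k$ and $0$, for $I=\emptyset,\{1\},\{2\},\{1,2\}$ respectively. The
first and last act on functions of mean zero. So all four have inverses
of norm $O(k)$. From \eq{amp} we conclude that
\[
  \|P^\flat\|_{H^{-r-4}}\le Ck^{C_r}n^{-1}
  \big(\|P^\flat\|_{H^{-r}}+1+|\bar P_{12}|\big).
\]
After $C_0+1$ iterations, this gives
$\|P^\flat\|_{H^{-r_0}}\le Ck^{C}n^{-1}(1+|\bar P_{12}|)$, with
$r_0=4C_0+4$. Recall that $n=k^{A+1}$. If $A$ is large, the contribution
of $P^\flat$ to each bracket in \eq{Gam} and \eq{mP} is therefore
$o(1+|\bar P_{12}|)$.

Now \eq{mP} gives $\bar P_{12}=O(k^2)$. Then
\[
  [\mathsf gP]=\bar P_\emptyset\int\mathsf g_{12}\,dx+O(k^2),
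\]
which has size at least $k^4/C$ by \eq{g12}. The last term in \eq{Gam}
is $O(k^C)=o(n)$. Hence $\Gamma\ne0$.
\end{proof}

\section{Formation of shocks}

We now place a very weak compression on a characteristic toward which
its neighbors converge.

\pf{Theorem \ref{T3}}
Let $s_0$ be the Sobolev index in the statement; we keep $s$ and $\eps$
for the parameters of Section 5. Choose an analytic nonconstant $b_0$
close to the given profile in $H^{s_0}$. Then fix $A>s_0+1$ and $k$ so
large that Lemmas \ref{Lres} and \ref{LGamma} apply, and $b_*$ is close
to $b_0$. Take $N=4$ and $M=14$. Since $dF^0[b_1]\ne0$, we can choose
$\lambda=O(\eps^2)$ so that
\beq\label{tune}
  \ell^0\cdot\Omega=n(\om_*+\eps^2\tilde\om).
\eeq
We use the profile $b_*+\lambda b_1$. By Lemma \ref{Lres} and the proof
of Corollary \ref{C1}, Lemma \ref{Lnf} applies to it, with the split
blocks. Put $\vartheta=\Omega t$, $\kappa=n|\Gamma|\eps^3$, and
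$\Theta=\ell^0\cdot\vartheta-nY+\arg\Gamma+\pi/2$. By \eq{Y} and
\eq{tune},
\beq\label{Theta}
  \Theta_t+c^{V^a}\Theta_x=-\kappa\sin\Theta+O(\eps^4)
  \quad\text{in }C^1 .
\eeq

Choose $x_0$ with $\Theta(0,x_0)\in2\pi\Z$, and $\phi\in C_c^\infty$
with $\phi'(0)=-1$. With $d=T^{10}\eta^2$, our data are
\[
  V(0)=\Pi_KV^a(0),\qquad
  U(0)=V(0)+\big(0,\ d\,T^{-10}\phi(T^{10}(x-x_0))\big).
\]
For large $s$ we have $\|U(0)\|_{H^{s_0}}\le C\eps$, and also
$|e(0)|_*\le C\eta^2$. Let $V$ solve \eq{model}.

\emph{The approximation.} We claim that, as long as $t\le T$ and
\eq{boot} holds,
\beq\label{close}
  \|V-V^a\|_s\le C\eps^5 .
\eeq
Since $V^a$ is bounded in $C^\infty$, \eq{Va} shows that
$\zeta^a=\Phi(\Pi_KV^a)$ satisfies the second estimate in \eq{zeta}. It
does so for all $\vartheta$, with $\pa_t=\Omega\cdot\pa_\vartheta$. Let
$\perp$ denote the components outside $\mathcal S$. The flow of $\cN$
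conserves $\|\zeta_\perp\|_s$, so $\cN(\zeta)_\perp=0$ when
$\zeta_\perp=0$. By Lemma \ref{Lnf},
\[
  \|(\Omega\cdot\pa_\vartheta-L)\zeta^a_\perp\|_s
  \le C\eps^{1/2}\|\zeta^a_\perp\|_s+C\eps^{M-1/2}.
\]
Now $\zeta^a_\perp$ is a trigonometric polynomial in $\vartheta$ of
degree at most $M^2$, with no $z_0$ component. On such functions
$\Omega\cdot\pa_\vartheta-L$ has a bounded inverse. Indeed, only
finitely many divisors $\ell\cdot\Omega\pm\om_l$, with
$l\notin\mathcal S\cup\{0\}$, can be small, and none vanishes at
$\eps=0$. So $\|\zeta^a_\perp\|_s\le C\eps^{M-1/2}$.

The curves $\zeta=\Phi(V)$ and $\zeta^a$ start at the same point. For
both of them, the $\perp$ component and the changes of the moduli
$|\zeta_i|$, $i\in\mathcal S$, are $O(T\eps^{M-1/2})$. On
$\{\zeta_\perp=0\}$, the field $\cN$ rotates each $\zeta_i$ at a real
rate which depends only on these moduli. So both curves are within
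$O(T^2\eps^{M-1/2})=O(\eps^5)$ of the same uniform rotation. Since
$d\Phi$ is close to the identity, \eq{close} follows. In particular,
the first bound in \eq{boot} cannot fail if $C_*$ is large.

\emph{Exponential growth.} Since $c^{V^a}$ is even in $\vartheta$, we
may apply Lemma \ref{Lcomp} with $\theta_\pm=Y_x(\pm\vartheta,x)$.
Differentiating \eq{Theta} in $x$ and using \eq{close}, we find
\[
  \beta_+=\kappa\cos\Theta+O(\eps^4),\qquad
  |\beta_-|\le\kappa+C\eps^4 .
\]
Let $\mathcal I$ be the largest interval in $[0,T]$ on which $U$ is
smooth, $\cM\le1$ and $|e|_*\le\eta^{3/2}$. By \eq{M} and \eq{interp},
$\|e\|_{C^1}\le C(\cM+|e|_*)$ there. So \eq{boot} holds on
$\mathcal I$, and $\varpi=o(\kappa^2)$ for large $s$.

Let $Z_0(t)$ be the value of $Z_+$ on the forward characteristic of $U$
issuing from $x_0$. By \eq{Theta}, $\Theta$ stays within $O(\eps)$ of
its initial value on this characteristic. Hence
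$\beta_+=\kappa+O(\eps^4)$ there. Initially $\cM\le Cd$ and
$Z_0\le-d/C$.

Define $t_1$ by $de^{2\kappa t_1}=\delta_1\kappa$, with $\delta_1$ a
small constant. Then $t_1=O(\eps^{-3}|\log\eps|)=o(T)$. Suppose that
$\cM\le4\cM(0)e^{2\kappa t}$ up to some time in $[0,t_1]$. Then
$\int\cM\,dt\le C\delta_1$, so Lemma \ref{Llow} gives
$|e|_*\le CT^{-9}d$. By \eq{varpi}, $\varpi\le T^{-2}de^{2\kappa t}$.
Integrating \eq{Z}, we get
\[
  \cM\le(1+o(1))\,e^{C\delta_1}\cM(0)\,e^{2\kappa t}.
\]
For small $\delta_1$ this improves the assumed bound, so
$[0,t_1]\subset\mathcal I$. The quadratic term in \eq{Z} is negative, so
$Z_0'\le2\beta_+Z_0+C\varpi$. It follows that
\[
  Z_0(t_1)\le-\kappa/C,\qquad\cM(t_1)\le C\kappa .
\]

\emph{Blowup.} For $t\ge t_1$ in $\mathcal I$, \eq{Z} gives
$Z_0'\le-Z_0^2/C$, because $\beta_+>0$ on that characteristic and
$\varpi=o(\kappa^2)$. So $\mathcal I$ ends before $t_1+C/\kappa<T$.

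On any characteristic, $\pa_\pm Z_\pm\le-Z_\pm^2/C_2$ whenever
$|Z_\pm|\ge C_3\kappa$. Here $C_3$ is large, and $C_2$ does not depend
on $s$. Hence $Z_\pm\le C_3\kappa$ throughout, and once $\cM$ exceeds
$C_3\kappa$ it satisfies $\cM'\ge\cM^2/C_2$. Therefore
\[
  \int_{\mathcal I}\cM\,dt\le C+C_2\log(1/\kappa).
\]
By Lemma \ref{Llow}, $|e|_*\le C\eps^{-C_4}\eta^2$, with $C_4$
independent of $s$. For large $s$ this is $o(\eta^{3/2})$. So
$\mathcal I$ ends at a time when $U$ is still smooth and $Z_+$ or $Z_-$
takes the value $-1$. At that time $y_+$ or $y_-$ is less than $-1/C$
somewhere, and up to that time $\|U\|_\infty\le C\eps$. Lemma
\ref{Lblow} now gives blowup, with $\|U\|_\infty\le C\eps$. Since $\eps$
is arbitrarily small, the first assertions are proved.

Finally, for each integer $l$, consider the entropy profiles which
admit data with $\|(p_0-\bar p,u_0)\|_{H^l}<1/l$ whose solution reaches
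the hypotheses of Lemma \ref{Lblow} with strict inequalities, and with
$U$ small enough to ensure $|p-\bar p|+|u|<1/l$ until blowup. This set
is open by continuous dependence, and we have shown that it is dense in
$C^\infty$. The intersection over $l$ is the required residual set.
\done

\section{Closed tubes and transverse MHD flow}

Suppose that $p(v,x)$ and $\bar v$ are even in $x$. Solutions with $v$
even and $u$ odd then describe flow in the tube $0\le x\le\pi$, with
$u=0$ at both ends. Theorem \ref{T2} remains true when $b_0$ is even and
only the cosines are kept in \eq{rand}. Indeed, a double eigenvalue has
one even and one odd eigenfunction, and the squares of their
derivatives are distinct even functions. So the eigenvalue is double
only on a hypersurface, and the profile is almost surely regular. The
functions $G$ in \eq{dF} are then even, so the cosines suffice for
\eq{slope}. Hence Theorem \ref{T1} holds in a closed tube, for almost
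every such profile and all small data with smooth reflections.

It was shown in \cite{CY} that smooth transverse magnetohydrodynamic
flow has the form \eq{sys}, with total pressure
$A_1(x)v^{-\gamma}+A_2(x)v^{-2}$. Here $A_1$ is determined by the
entropy and $A_2$ by the magnetic field. Theorem \ref{T1} applies as it
stands. For $\gamma=2$ this pressure has the form \eq{poly}, with
$\log(A_1+A_2)$ in place of $S$, so Corollary \ref{C1} and Theorem
\ref{T3} apply too. In this case a generic periodic magnetic field
postpones shocks beyond every power of $1/\eps$, even at constant
entropy.

\end{document}
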